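\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\newtheorem{rk}[thm]{Remark}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\CP}{\mathcal P}
\newcommand{\sub}{\subseteq}
\newcommand{\eps}{\varepsilon}

\title{Linear pairs and the Elekes--Szab\'o problem\\ without general position}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $V$ be a ternary semialgebraic or complex algebraic relation, on sets of any dimension, in which two coordinates always leave finitely many choices for the third. We show that either $V$ has $O(n^{2-\eta})$ points in every $n\times n\times n$ grid, where $\eta>0$ depends only on the dimensions, or $V$ contains a local copy of the graph of addition. The grid is not assumed to be in general position. The main tool is a partition of a finite subset of $\R^d$ which all semialgebraic maps of bounded complexity almost respect.
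\end{abstract}

\section{Introduction}

Our main result is:

\begin{thm}\label{main}
Let $X_1,X_2,X_3$ be semialgebraic sets of dimensions $d_1,d_2,d_3$, and let $V\sub X_1\times X_2\times X_3$ be a semialgebraic set whose three projections to $X_i\times X_j$ have finite fibres. Put $\eta=10^{-(d_1+d_2)}$. Then exactly one of the following holds.

(1) There is $K$ such that $|V\cap(A\times B\times C)|\le Kn^{2-\eta}$ for all $n$ and all sets $A,B,C$ of size at most $n$.

(2) There are injective analytic arcs $\gamma_i$ in $X_i$, defined near $0\in\R$, such that $(\gamma_1(u),\gamma_2(v),\gamma_3(u+v))\in V$ for all small $u,v$.
\end{thm}

In case (2) some grids contain $n(n+1)/2$ points of $V$. For complex varieties, (2) means that a subvariety of $V$ is in coordinatewise correspondence with the graph of a commutative algebraic group (Theorem \ref{complex}). As an application, $n$ points on a fixed compact real algebraic set span $O(n^{2-\eta})$ collinear triples (Corollary \ref{orchard}).

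The problem of deciding which relations admit such a power saving goes back to Elekes and R\'onyai \cite{ER} and Elekes and Szab\'o \cite{ES}. For curves it was solved in \cite{ES}; better exponents are in \cite{RSZ,SZ}, and an o-minimal version is in \cite{CPS}. In higher dimension, \cite{ES} requires the finite sets to be in {\em general position}, that is, to have boundedly many points on each proper subvariety of bounded degree. Bays and Breuillard \cite{BB} allowed a small power of $n$ there, and showed that without general position $V$ itself need not come from a group. Beyond that range, the results known to us concern particular relations: group operations \cite{BDZ1}, collinearity on cubic surfaces \cite{BDZ2}, and polynomial automorphisms of the plane \cite{BZ}. Theorem \ref{main} answers the question for all $V$ and arbitrary finite sets. We do not settle the finer problem, studied in those three papers, of classifying the relations with no power saving on sets in {\em weak} general position. For it, Theorem \ref{weak} gives a necessary condition.

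The proof adapts an argument of Otero and Peterzil \cite[Theorem 3.1]{OP}. They enclose an abstract subgroup of a definable group in a definable set $X$ of least dimension $d$. Minimality, used twice, shows that $X\cap(g+X)$ has dimension $d$ for a $d$-dimensional set of $g$, and a comparison of germs at generic points then yields a local group. We have no group to start from, only a grid with many triples. We lower the dimension for as long as a smaller set catches a sizeable part of the grid. The same two uses of minimality then produce what we call {\em linear pairs}, and a curve of linear pairs yields a local group. Closure under addition is replaced by a partition theorem, which extends to all dimensions the proximity method of Solymosi and Zahl \cite{SZ}.

\section{Linear pairs}

In this section $d_1,d_2\ge1$, except in Definition \ref{latin}, which also allows the value $0$ (the space $\R^0$ is a point). For semialgebraic geometry we refer to \cite{BCR,vdD}.

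A subset of $\R^m$ has {\em complexity at most $\kappa$} if $m\le\kappa$ and it is a Boolean combination of at most $\kappa$ sets $\{F>0\}$, with $F$ a polynomial of degree at most $\kappa$. The complexity of a partial map is that of its graph. Consider a set obtained from sets of complexity at most $\kappa$ by a fixed first order formula, which may use real parameters and refer to dimensions of fibres. Its complexity is bounded in terms of $\kappa$ and the formula, and so is its size when it is finite. Analytic cell decomposition, applied in families, gives:

\begin{fact}\label{cells}
A set $Y$ of complexity at most $\kappa$ is a disjoint union of boundedly many sets of bounded complexity, each of which is mapped bijectively by a coordinate projection onto an open subset of some $\R^e$, $e\le\dim Y$, with analytic inverse. The bounds depend only on $\kappa$.
\end{fact}

\begin{definition}\label{latin}
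\emph{1)} A semialgebraic set $V\sub\R^{d_1}\times\R^{d_2}\times\R^{d_3}$ is {\em Latin} if any two coordinates of a point of $V$ determine the third. We then write $x*y=z$ for $(x,y,z)\in V$. Thus $*$ is a partial operation with cancellation on both sides. An equation involving $*$ asserts that both sides are defined.

\emph{2)} An {\em additive germ} in $V$ is a triple of arcs as in Theorem \ref{main}(2).
\end{definition}

\begin{definition}\label{linear}
Let $V$ be Latin. For $a,a',x,x'\in\R^{d_1}$ put
\begin{align*}
T(a,a';x,x')&=\{y\in\R^{d_2}:\exists y_1\ (a*y_1=x*y\ \text{ and }\ a'*y_1=x'*y)\},\\
D(a,a')&=\{x\in\R^{d_1}:\exists x'\ \dim T(a,a';x,x')=d_2\}.
\end{align*}
The pair $(a,a')$ is {\em linear} if $\dim D(a,a')=d_1$. We denote by $N_a$ the set of all $a'$ such that $(a,a')$ is linear.
\end{definition}

All these sets have complexity bounded in terms of that of $V$. Linear pairs are a local form of the nucleus of a quasigroup.

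\begin{example}
If $*$ is addition on $\R^d$, then $T(a,a';x,x')=\R^d$ when $x'-x=a'-a$, so every pair is linear. Now take the non-associative operation
$$(x_1,x_2)*(y_1,y_2)=(x_1+y_1+x_2^2y_2^2,\ x_2+y_2),$$
of the kind used in \cite{BB}. The set $\{1,\dots,N^4\}\times\{1,\dots,N\}$ carries quadratically many triples, and every pair $(a,a+(h,0))$ is linear.
\end{example}

The next lemma plays the role of \cite[Lemma 2.7 and Corollary 2.8]{OP}.

\begin{lem}\label{germ}
Let $V$ be Latin. If $N_a$ is infinite for some $a$, then $V$ contains an additive germ.
\end{lem}

\begin{proof}
Take an injective semialgebraic map $s\mapsto a_s$ from an interval into $N_a$. By semialgebraic choice there is a semialgebraic map $\tau(s,x)$, defined for $x\in D(a,a_s)$, with $\dim T(a,a_s;x,\tau(s,x))=d_2$. The set
$$\{(s,x,y):x\in D(a,a_s),\ y\in T(a,a_s;x,\tau(s,x))\}$$
has dimension $1+d_1+d_2$, so it contains an open box $J\times U\times W$. For $(x,y)\in U\times W$ let $F(x,y)\in\R^{d_2}$ be the unique $y_1$ with $a*y_1=x*y$. On the box we have
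\begin{equation}\label{two}
a*F(x,y)=x*y,\qquad a_s*F(x,y)=\tau(s,x)*y.
\end{equation}
By cancellation, the first equation shows that $F$ is injective in each of its two variables. The second then shows the same for $\tau$. After shrinking the box we may assume that $*$, $F$ and $\tau$ are analytic. By the constant rank theorem we may also assume that $\partial_yF$ and $\partial_x\tau$ are invertible and that $\partial_s\tau\neq0$.

Fix $(s_0,x_0,y_0)$ in the box and put $z_0=F(x_0,y_0)$. From now on all variables are close to these values. Let $G$ be the local inverse of $F(x_0,\cdot)$, and define an analytic map $\rho$ by
$$\tau(s_0,\rho(s,x))=\tau(s,x),\qquad \rho(s_0,x)=x.$$
Using (\ref{two}) twice,
$$a_{s_0}*F(\rho(s,x),y)=\tau(s,x)*y=a_s*F(x,y).$$
Hence $F(\rho(s,x),y)$ depends only on $s$ and $F(x,y)$. Since $F$ takes the same value at $(x,y)$ and at $(x_0,G(F(x,y)))$, we get
$$F(\rho(s,x),y)=F\big(\rho(s,x_0),G(F(x,y))\big).$$
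Put $\xi(x)=\partial_s\rho(s_0,x)$ and $\zeta(z)=\partial_xF(x_0,G(z))\,\xi(x_0)$. These are analytic vector fields, and $\xi(x_0)\ne0$. Differentiating the last identity at $s=s_0$ gives
$$\partial_xF(x,y)\,\xi(x)=\zeta(F(x,y)).$$
So the local flows $\phi_u$ of $\xi$ and $\psi_u$ of $\zeta$ satisfy
\begin{equation}\label{flow}
F(\phi_u(x),y)=\psi_u(F(x,y)).
\end{equation}

Let $\gamma_1(u)=\phi_u(x_0)$, $\gamma_2(v)=G(\psi_v(z_0))$ and $\gamma_3(u)=\gamma_1(u)*y_0$. By (\ref{flow}),
$$F(\gamma_1(u),\gamma_2(v))=\psi_u(\psi_v(z_0))=\psi_{u+v}(z_0)=F(\gamma_1(u+v),y_0).$$
By (\ref{two}) this says that $\gamma_1(u)*\gamma_2(v)=\gamma_3(u+v)$. The arc $\gamma_1$ is injective near $0$ because $\xi(x_0)\neq0$. Then $\gamma_3$ is injective by cancellation, and so is $\gamma_2$, because $x_0*\gamma_2(v)=\gamma_3(v)$.
\end{proof}

\begin{rk}\label{symmetry}
Equation (\ref{flow}) gives more than one germ. On a nonempty open subset of $V$ there is a nontrivial local flow which acts separately on the first and third coordinates and fixes the second.
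\end{rk}

\section{Partitions respected by semialgebraic maps}

In this section $A$ is an arbitrary finite subset of $\R^d$. For a weight function $w:A\to[0,\infty)$ and $A'\sub A$, we write $w(A')$ for the total weight of $A'$.

\begin{thm}\label{partition}
For all $d,\kappa\ge1$ and $\eps>0$ there is $K$ with the following property. Let $n\ge2$, $1\le t\le n$, $|A|\le n$, and let $w$ be a weight function on $A$. Put $\ell=\log_2(2n)$. Then there are $A^*\sub A$ and a partition $\CP$ of $A^*$ such that:

(i) $w(A^*)\ge w(A)/(4\ell^d)$;

(ii) every block of $\CP$ has at most $t$ elements;

(iii) for every partial map $g$ from $\R^d$ to $\R^d$ of complexity at most $\kappa$, at most $K(n/t)^{1+\eps}$ pairs $(P,P')\in\CP^2$ satisfy $g(P)\cap P'\ne\emptyset$.
\end{thm}

For $d=1$ one can cut $A$ into runs of consecutive points. In general we iterate polynomial partitions of bounded degree, as in \cite{ST,MP}. What matters here is that all blocks descend to a lower dimension at the same moment. We need two known results.

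\begin{fact}[{\cite[Theorem 4.1]{GK}}]\label{gk}
For $e\ge1$ there is $c_e$ such that, for every finite $S\sub\R^e$ and $r\ge1$, there is a nonzero polynomial $F$ of degree at most $r$ for which each connected component of $\{F\ne0\}$ contains at most $c_e|S|/r^e$ points of $S$.
\end{fact}

\begin{fact}[{\cite{BaB}, \cite[Theorem A.2]{ST}}]\label{bezout}
Let $\Gamma\sub\R^m$ have complexity at most $\mu$ and dimension at most $e$. If $F$ is a polynomial of degree at most $r$, where $r\ge1$, then $\Gamma$ meets at most $Cr^e$ connected components of $\{F\neq0\}$, with $C$ depending only on $\mu$ and $e$.
\end{fact}

The second fact is usually stated for algebraic sets. Our form follows because $\Gamma$ lies in an algebraic set of dimension at most $e$ and bounded degree: each projection of $\Gamma$ to $e+1$ coordinates has empty interior, so a nonzero polynomial of bounded degree vanishes on it.

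\begin{proof}[Proof of Theorem \ref{partition}]
Call a partial map {\em admissible} if it is as in (iii). A {\em chart of level $e$} is a pair $(Y,\pi)$, where $Y\sub\R^d$ has complexity at most $\lambda_e$ and $\pi:\R^d\to\R^e$ is a coordinate projection which is injective on $Y$. We choose the numbers $\lambda_e$, together with some other constants, by downward induction. Let $\lambda_d$ be large enough for $(\R^d,\mathrm{id})$ to be a chart.

Suppose that $\lambda_e$ is chosen and $e\ge1$. For an admissible $g$ and charts $(Y,\pi)$, $(Y',\pi')$ of level $e$, the set
\begin{equation}\label{graph}
\{(\pi x,\pi'g(x)):x\in Y,\ g(x)\in Y'\}\sub\R^{2e}
\end{equation}
has dimension at most $e$ and bounded complexity. Let $F,F'$ be polynomials on $\R^e$ of degree at most $r$. By Fact \ref{bezout}, applied to $F(x)F'(x')$, the set (\ref{graph}) meets at most $C_er^e$ products of a component of $\{F\neq0\}$ with a component of $\{F'\neq0\}$. The constant $C_e$ does not depend on $r$. Choose $r_e$ so large that $q_e=r_e^e/c_e$ satisfies
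$$q_e\ge2,\qquad C_er_e^e\le q_e^{1+\eps}.$$
If $F\neq0$ has degree at most $r_e$, then $\{x\in Y:F(\pi x)=0\}$ has dimension at most $e-1$ and bounded complexity. By Fact \ref{cells} we can choose $\lambda_{e-1}$ and $L_e$ so that every such set is a disjoint union of at most $L_e$ charts of level $e-1$. None of these constants depends on $A$, $n$, $t$ or $w$.

We now construct a sequence of stages. A stage consists of a set $A'\sub A$, a partition of $A'$, and numbers $e,s,M$ such that:
\begin{itemize}
\item each block $P$ has at most $s$ elements and lies in a chart $(Y_P,\pi_P)$ of level $e$;
\item for each admissible $g$, at most $M$ pairs of blocks satisfy $g(P)\cap P'\neq\emptyset$.
\end{itemize}
We start with the single block $A$ and $(e,s,M)=(d,n,1)$, and we stop when $s\le t$ or $e=0$. At any other stage, use Fact \ref{gk} to choose for each block $P$ a polynomial $F_P$ of degree at most $r_e$ for the set $\pi_P(P)$. Let $Z$ be the union over all blocks of the sets $\{x\in P:F_P(\pi_Px)=0\}$.

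\medskip
\noindent{\bf Case 1} $w(Z)\le w(A')/\ell$. Discard $Z$, and split what remains of each $P$ according to the component of $\{F_P\neq0\}$ containing $\pi_Px$. The new blocks keep the chart of $P$. Their size is at most $s/q_e$. By the bound for (\ref{graph}), each pair counted by $M$ gives at most $q_e^{1+\eps}$ new pairs. So we pass to $(e,\ s/q_e,\ q_e^{1+\eps}M)$.

\medskip
\noindent{\bf Case 2} $w(Z)>w(A')/\ell$. Keep only $Z$, and split each $P\cap Z$ among at most $L_e$ charts of level $e-1$. We pass to $(e-1,\ s,\ L_e^2M)$.

\medskip
Case 1 at least halves $s$ and occurs only when $s>1$, so it occurs at most $\ell$ times. Case 2 occurs at most $d$ times. The process therefore stops, and we take $A^*$ and $\CP$ from the last stage. As $\ell\ge2$,
$$w(A^*)\ge(1-1/\ell)^{\ell}\,\ell^{-d}\,w(A)\ge w(A)/(4\ell^d).$$
A chart of level $0$ has at most one point, so (ii) holds for either reason of stopping. Finally, at every stage $M\le(n/s)^{1+\eps}\prod_eL_e^2$ and $s\ge t/\max_eq_e$. This gives (iii).
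\end{proof}

\section{The main result: weak general position}

In this section $V\sub\R^{d_1}\times\R^{d_2}\times\R^{d_3}$ is Latin, of complexity at most $\kappa$, and $d_1,d_2\geq1$. We fix $\lambda=\lambda(\kappa)$ bounding the complexity of the sets in Definition \ref{linear} and of the partial maps
$$g_{y_1,y}:a\mapsto x,\quad\text{where }a*y_1=x*y.$$
A finite set $A\sub\R^d$ is {\em $\beta$-general} if every subset of $\R^d$ of complexity at most $\lambda$ and dimension less than $d$ contains at most $\beta$ points of $A$.

\begin{thm}\label{weak}
Assume that $N_a$ is finite for every $a$. Let $A,B,C$ have size at most $n$, let $1\le\beta\le n$, and suppose that $A$ and $B$ are $\beta$-general. Then for every $\eps>0$,
$$|V\cap(A\times B\times C)|\le Kn^{2+\eps}(\beta/n)^{1/8},$$
where $K$ depends only on $\kappa$ and $\eps$.
\end{thm}

Thus there is a power saving on $n^{1-\delta}$-general sets, for every fixed $\delta>0$, unless $V$ has a symmetry as in Remark \ref{symmetry}.

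\begin{proof}
We may assume $n\ge2$. The constants $K_i$ below depend only on $\kappa$ and $\eps$. Since the sets $N_a$ are finite and of bounded complexity, $|N_a|\le K_1$ for all $a$.

Put $t=(n/\beta)^{1/2}$. For $a\in A$, let $w(a)$ be the number of points of $V\cap(A\times B\times C)$ with first coordinate $a$. Apply Theorem \ref{partition}, with $\lambda$ in place of $\kappa$, to obtain $A^*$ and $\CP$. Write $I=w(A^*)$, and let $P_a$ be the block containing $a$. As in \cite{ES}, consider
$$Q=\{(a,x,y_1,y)\in A^*\times A^*\times B\times B:a*y_1=x*y\}.$$
The $I$ triples over $A^*$ have at most $n$ different third coordinates, so $|Q|\ge I^2/n$ by the Cauchy--Schwarz inequality.

Send $(a,x,y_1,y)\in Q$ to $(P_a,P_x,y_1,y)$. Since $x=g_{y_1,y}(a)$, Theorem \ref{partition}(iii) shows that this map has at most $K_2n^2(n/t)^{1+\eps}$ values. Let $R$ be the number of ordered pairs of elements of $Q$ with the same value. By Cauchy--Schwarz again,
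\begin{equation}\label{lower}
I^4\le n^2|Q|^2\le K_2\,n^{5+\eps}\,t^{-1}R.
\end{equation}

\noindent{\bf Claim} $R\le(K_1+2)n^3$.

\noindent{\bf Proof} The number $R$ counts the tuples $(a,a',x,x',y_1,y)\in(A^*)^4\times B^2$ with
$$P_a=P_{a'},\qquad P_x=P_{x'},\qquad a*y_1=x*y,\qquad a'*y_1=x'*y.$$
Such a tuple is determined by $(a,a',x,y)$, and it has $y\in T(a,a';x,x')$. At most $nt$ ordered pairs of points lie in a common block. We divide the tuples into three kinds.

Suppose first that $\dim T(a,a';x,x')<d_2$. There are at most $(nt)^2$ choices for $(a,a',x,x')$. Since $B$ is $\beta$-general, there are then at most $\beta$ choices for $y$. This gives at most $n^2t^2\beta=n^3$ tuples.

In the remaining tuples $x\in D(a,a')$. Suppose next that $(a,a')$ is not linear, so that $\dim D(a,a')<d_1$. There are at most $nt$ choices for $(a,a')$. Since $A$ is $\beta$-general, there are then at most $\beta$ choices for $x$, and at most $n$ for $y$. This gives at most $n^2t\beta\le n^3$ tuples.

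Finally, at most $K_1n$ pairs $(a,a')\in A^2$ are linear, and each of them occurs in at most $n^2$ tuples. {\bf End of Claim.}

\medskip
By (\ref{lower}) and the claim, $I\le K_3n^{2+\eps/4}t^{-1/4}$. The theorem follows, since $t^{-1/4}=(\beta/n)^{1/8}$ and the number to be bounded is $w(A)\le4\ell^{d_1}I$, with $\ell=\log_2(2n)$.
\end{proof}

\section{The main result: general case}

From here on the finite sets are arbitrary. We treat Latin relations first.

\begin{lem}\label{induction}
Let $V\sub\R^{d_1}\times\R^{d_2}\times\R^{d_3}$ be Latin, of complexity at most $\kappa$, and with no additive germ. Put $\eta=10^{-(d_1+d_2)}$. If $A,B,C$ have size at most $n$, then $|V\cap(A\times B\times C)|\le Kn^{2-\eta}$, where $K$ depends only on $\kappa$.
\end{lem}

\begin{proof}
We use induction on $d_1+d_2$, for all $\kappa$ at once. If $d_1=0$ or $d_2=0$ there are at most $n$ triples. So assume $d_1,d_2\ge1$, take $\lambda$ as in Section 4, and put $\beta=n^{1-9\eta}$.

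As long as some set $Y\sub\R^{d_1}$ of complexity at most $\lambda$ and dimension less than $d_1$ contains more than $\beta$ of the remaining points of $A$, remove these points. After at most $n/\beta=n^{9\eta}$ steps we are left with a $\beta$-general set $A'$. In the same way we obtain a $\beta$-general $B'\sub B$.

Consider one of the removed sets $Y$, say for $A$. Split it by Fact \ref{cells}, and let $Y'$ be a piece, with projection $\pi:Y'\to\R^e$, $e<d_1$. The relation
$$V'=\{(\pi x,y,z):x\in Y',\ (x,y,z)\in V\}$$
is Latin and of bounded complexity. It has no additive germ, since the analytic inverse of $\pi$ would carry such a germ to one in $V$. By induction, $V'$ has $O(n^{2-10\eta})$ points in any grid with sides at most $n$. The sets removed from $B$ are handled likewise. Hence the triples which use a removed point number
$$O(n^{9\eta}\cdot n^{2-10\eta})=O(n^{2-\eta}).$$

By Lemma \ref{germ} every $N_a$ is finite. So Theorem \ref{weak}, with $\eps=\eta/8$, shows that $A'\times B'\times C$ contains $O(n^{2+\eta/8-9\eta/8})=O(n^{2-\eta})$ points of $V$. All the implied constants depend only on $\kappa$.
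\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose (2) holds. For a small $\delta>0$ take the sets $\{\gamma_i(j\delta):0\le j<n\}$, $i=1,2,3$. Their product contains at least $n(n+1)/2$ points of $V$, so (1) fails.

Suppose (2) fails. For $p\in V$ and $i=1,2,3$, let $j_i(p)$ be the position of $p$, in the lexicographic order, among the points of $V$ which agree with $p$ outside the $i$th coordinate. These numbers are bounded, and the level sets of $(j_1,j_2,j_3)$ are Latin. Split $X_1$ and $X_2$ by Fact \ref{cells} and project, as in the last proof. This reduces the count to finitely many Latin relations in spaces $\R^{e_1}\times\R^{e_2}\times\R^m$ with $e_1\le d_1$ and $e_2\le d_2$, none of which has an additive germ. Now Lemma \ref{induction} gives (1).
\end{proof}

We turn to complex varieties. The following is Hrushovski's group configuration theorem for algebraically closed fields (see \cite[Chapter 5]{Pi}); it is also the source of the group in \cite{ES}.

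\begin{fact}\label{config}
Let $k_0\sub\C$ be a countable algebraically closed field. Attach to the six vertices of a complete quadrilateral complex tuples of transcendence degree $e\ge1$ over $k_0$. Assume that any three non-collinear tuples are independent over $k_0$, and that of any three collinear tuples each is algebraic over $k_0$ and the other two. Let $b_1,b_2,b_3$ be the tuples on one line. Then there are a countable algebraically closed field $k$ with $k_0\sub k\sub\C$, a connected algebraic group $G$ of dimension $e$ over $k$, and independent generic $g_1,g_2\in G$, such that $b_1,b_2,b_3$ are interalgebraic over $k$ with $g_1,g_2,g_1g_2$ respectively.
\end{fact}

\begin{thm}\label{complex}
Let $X_1,X_2,X_3$ be complex affine varieties of dimensions $d_1,d_2,d_3$, and let $V\sub X_1\times X_2\times X_3$ be a constructible set whose projections to $X_i\times X_j$ have finite fibres. Put $\eta=10^{-2(d_1+d_2)}$. Then exactly one of the following holds.

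(1) $V$ has $O(n^{2-\eta})$ points in every grid with sides at most $n$.

(2) Over some countable algebraically closed field $k\sub\C$ of definition of $V$, there are a connected commutative algebraic group $G$ of positive dimension, independent generic $g_1,g_2\in G$, and $(a_1,a_2,a_3)\in V$, such that $a_1,a_2,a_3$ are interalgebraic over $k$ with $g_1,g_2,g_1+g_2$ respectively.
\end{thm}

\begin{proof}
Assume (2), and take $h\in G$ generic over $k(g_1,g_2)$; it has infinite order. For $0\le i,j<n$ the pair $(g_1+ih,g_2+jh)$ is generic over $k$. So it is the image of $(g_1,g_2)$ under an automorphism of $\C$ over $k$. Let $p_{ij}\in V$ be the image of $(a_1,a_2,a_3)$. The coordinates of $p_{ij}$ lie in finite sets of bounded size which depend only on $i$, $j$ and $i+j$ respectively. Conversely, $p_{ij}$ leaves boundedly many choices for $(i,j)$. Thus a grid with sides $O(n)$ contains at least $cn^2$ points of $V$, for some $c>0$, and (1) fails.

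Now assume that (1) fails. Identifying $\C$ with $\R^2$, Theorem \ref{main} gives an additive germ $(\gamma_1,\gamma_2,\gamma_3)$. The complex Zariski closure $Y$ of $\gamma_1$ has positive dimension, and it is irreducible because $\gamma_1$ is analytic. Let $k_0$ be a countable algebraically closed field over which $V$, $Y$ and the points $\gamma_i(0)$ are defined. Setting one of the two parameters equal to $0$, we see that $\gamma_1(u),\gamma_2(u),\gamma_3(u)$ are interalgebraic over $k_0$ for all small $u$. Hence each of $\gamma_1(u),\gamma_1(v),\gamma_1(u+v)$ is algebraic over $k_0$ and the other two.

A polynomial which does not vanish on $Y^3$ restricts to a nonzero analytic function of $(u,v,w)$ on the points $(\gamma_1(u),\gamma_1(v),\gamma_1(w))$. So these points are generic in $Y^3$ over $k_0$ for $(u,v,w)$ outside a null set. We can therefore choose small $u,v,w$ such that any three linearly independent forms among
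$$u,\quad v,\quad w,\quad u+v,\quad v+w,\quad u+v+w$$
are sent by $\gamma_1$ to a generic point of $Y^3$. The six values of $\gamma_1$ satisfy the hypothesis of Fact \ref{config}. This gives (2) for the point $(\gamma_1(u),\gamma_2(v),\gamma_3(u+v))$, except that $G$ may be non-commutative.

Let $H$ be a connected commutative subgroup of $G$, of positive dimension and defined over $k$. (Take $G$ itself if it is an abelian variety, and otherwise a one-dimensional subgroup of its linear part.) Let $h_1,h_2\in H$ be independent and generic over $k(g_1,g_2)$. The pair $(g_1h_1,h_2g_2)$ is generic in $G^2$ over $k$, so some point of $V$ has coordinates interalgebraic over $k$ with $g_1h_1$, $h_2g_2$ and $g_1h_1h_2g_2$. Over the algebraic closure of $k(g_1,g_2)$ they are interalgebraic with $h_1$, $h_2$ and $h_1h_2$, as required.
\end{proof}

We end with the orchard problem, which was treated for plane curves in \cite{ES2} and for cubic surfaces in \cite{BDZ2}. We use the projective dual of the Graf--Sauer theorem on hexagonal webs of lines (see \cite[Chapter 1]{PP}).

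\begin{fact}\label{gs}
Let $\gamma_1,\gamma_2,\gamma_3$ be analytic arcs in $\R^2$, none contained in a line. If $\gamma_1(u),\gamma_2(v),\gamma_3(u+v)$ are distinct and collinear for all small $u,v$, then the three arcs lie on one cubic curve.
\end{fact}

\begin{cor}\label{orchard}
Let $X\sub\R^m$ be a real algebraic set of dimension $d$ which contains no line and no irreducible plane cubic curve; for instance, let $X$ be compact. Then any $n$ points of $X$ span $O(n^{2-\eta})$ collinear triples, where $\eta=10^{-2d}$.
\end{cor}

\begin{proof}
Let $V$ be the set of triples of distinct collinear points of $X$. Its projections have finite fibres, because $X$ contains no line. By Theorem \ref{main} it is enough to show that $V$ has no additive germ. Suppose that $(\gamma_1,\gamma_2,\gamma_3)$ is one. No $\gamma_i$ lies in a line, since $X$ would contain that line.

Put $\hat\gamma_i=(1,\gamma_i)\in\R^{m+1}$. There are nowhere vanishing analytic functions $\alpha_1,\alpha_2$ of $(u,v)$ with
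$$\hat\gamma_3(u+v)=\alpha_1\hat\gamma_1(u)+\alpha_2\hat\gamma_2(v).$$
Fix $u$ and let $L_u$ be the span of $\hat\gamma_1(u)$ and $\hat\gamma_1'(u)$. Applying $\partial_u-\partial_v$ shows that, modulo $L_u$, the derivative $\hat\gamma_2'(v)$ is an analytic scalar multiple of $\hat\gamma_2(v)$. So $\hat\gamma_2$ stays in a subspace of dimension at most $3$ which contains $L_u$. As $\gamma_2$ does not lie in a line, this subspace is the span of $\hat\gamma_2$, and does not depend on $u$. Hence all three arcs lie in one plane.

By Fact \ref{gs} they lie on a cubic. They cannot all lie on one irreducible conic, which has no three collinear points, and none lies on a line. So the cubic is irreducible. It is the Zariski closure of $\gamma_1$, so it is contained in $X$, a contradiction.

Finally, lines and real plane cubics are unbounded, so a compact $X$ satisfies the hypothesis.
\end{proof}

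\end{document}
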